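# Moments of vector-valued multiple Wiener–Itô integrals and the resulting tail estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Adamczak, Latała and Meller on two-sided moment estimates for Gaussian chaoses, for every order and in every Banach space. The constant in front of the expected norm can be taken arbitrarily close to one. The proof uses the sum and the difference of two independent copies of a Gaussian vector, and needs no chaining. As consequences, we obtain a short proof of Latała's theorem on real chaoses, two-sided moment and tail estimates for vector-valued Gaussian polynomials, and a characterization of the concentration of their norms.

## 1. Introduction

Let $g_1,\dots,g_d$ be independent standard Gaussian vectors in $\mathbb R^n$, and let $a=(a_{i_1,\dots,i_d})$ be an array with entries in a real Banach space $\mathbb B$. Consider the decoupled Gaussian chaos
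$$
Y=\sum a_{i_1,\dots,i_d}\,g_1(i_1)\cdots g_d(i_d)=\langle a,g_1\otimes\cdots\otimes g_d\rangle .
$$
When $a$ is symmetric, the moments $\|Y\|_p=(E\|Y\|^p)^{1/p}$ are comparable to those of the multiple Wiener–Itô integral with kernel $a$. A basic problem is to determine them up to factors depending only on $d$. We denote such a two-sided estimate by $\asymp_d$.

A *partial partition* $\mathcal P$ of $[d]=\{1,\dots,d\}$ is a possibly empty family of disjoint nonempty subsets of $[d]$, called blocks. Let $|\mathcal P|$ be the number of blocks and $\mathcal P^c$ the set of indices lying in no block. Let $T_{\mathcal P}$ be the set of products $\bigotimes_{I\in\mathcal P}x_I$, where each $x_I\in(\mathbb R^n)^{\otimes I}$ has Euclidean norm at most one. Put $g_J=\bigotimes_{j\in J}g_j$. The real case was settled in [8].

**Theorem 1.1 (Latała).** *If $\mathbb B=\mathbb R$ and $p\ge2$, then*
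$$
\|Y\|_p\asymp_d\max_{\mathcal P:\ \mathcal P^c=\varnothing}\ p^{|\mathcal P|/2}\sup_{x\in T_{\mathcal P}}\langle a,x\rangle .
$$

Its proof, like the later one by Lehec [10], rests on a delicate chaining argument. For general $\mathbb B$ there is an older estimate [5, 4].

**Theorem 1.2 (Borell, Arcones–Giné).** *For $p\ge 2$,*
$$
\|Y\|_p\asymp_d\max_{\mathcal P}\ p^{|\mathcal P|/2}\,E\sup_{x\in T_{\mathcal P}}\|\langle a,x\otimes g_{\mathcal P^c}\rangle\| ,
$$
*where $\mathcal P$ runs over the partial partitions whose blocks are singletons.*

The right-hand side involves expected injective norms of random tensors, which are hard to evaluate even when $\mathbb B=\mathbb R$. Adamczak, Latała and Meller conjectured that the supremum can be moved outside the expectation, provided that larger blocks are allowed. See [1] for $d=2$ and [2] for general $d$.

**Conjecture 1.3 (Adamczak–Latała–Meller).** *For every Banach space $\mathbb B$ and every $p\ge1$,*
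$$
\|Y\|_p\asymp_d\max_{\mathcal P}\ p^{|\mathcal P|/2}\sup_{x\in T_{\mathcal P}}E\|\langle a,x\otimes g_{\mathcal P^c}\rangle\| ,\tag{1.1}
$$
*where $\mathcal P$ runs over all partial partitions of $[d]$.*

They proved the lower bound in (1.1). They also proved an upper bound containing additional terms, in which products of Gaussian vectors are replaced by tensors with independent Gaussian entries. This gives (1.1) for a class of spaces including $L_q$, $q<\infty$, with constants depending on the space. For $d=2$ they obtained it in all spaces up to logarithmic factors. As far as we know, the conjecture has remained open for every $d\ge2$.

One step of our proof resembles a device of Nourdin and Rosiński [11]. To prove the fourth moment theorem, they take two independent copies of a multiple integral and study the dependence between their sum and their difference, which they measure by contractions of kernels. We use a sum and a difference of independent copies inside a supremum. If $g,g'$ are independent standard Gaussian vectors and $A$ is a matrix, then
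$$
|Ag|^2-|Ag'|^2=2\Big\langle A\frac{g+g'}{\sqrt2},\,A\frac{g-g'}{\sqrt2}\Big\rangle,\tag{1.2}
$$
and the two rotated vectors are again independent. So $\sup_A|Ag|^2$ is controlled by $\sup_A\langle Ag,Ag'\rangle$.

This decoupling is classical [4]. Krahmer, Mendelson and Rauhut [6] combined it with chaining on the set of matrices and a self-bounding argument. We instead freeze $g$ and discretize the *random* set $\{Ag\}$ at a single scale. The net is independent of $g'$, and the discretization error is multiplied by the quantity being estimated, so it can be absorbed.

In Theorem 3.1 we prove Conjecture 1.3 in a stronger form, which bounds the deviations of $\|Y\|$ from its mean. It follows from Theorem 3.3, which exchanges suprema and expectations. Latała's theorem is not used, and is recovered as a special case. Theorem 4.1 and Corollary 4.3 give the moments and tails of arbitrary vector-valued Gaussian polynomials.

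Section 2 collects Gaussian facts and proves the lemmas, of which Lemma 2.5 is the key one. Section 3 contains the main results, and Section 4 their consequences for polynomials. Section 5 treats the concentration of norms and chaoses in non-Gaussian variables.

## 2. Preliminaries

Let $\mathfrak H_1,\dots,\mathfrak H_d$ be finite-dimensional Euclidean spaces, with independent standard Gaussian vectors $g_i\in\mathfrak H_i$. For $I\subset[d]$ put $\mathfrak H_I=\bigotimes_{i\in I}\mathfrak H_i$. The Euclidean (Hilbert–Schmidt) norm is written $|\cdot|$. Tensor factors are always rearranged in their natural order, and empty products equal $1$. We write $E_i$ for integration in $g_i$. Constants $C,c$ are universal, and $C_d$ depends only on $d$. They may change from line to line.

Let $N$ be a seminorm on $\mathfrak H_{[d]}$. We call $d$ its *order*. For a partial partition $\mathcal P$, define $T_{\mathcal P}$ as above, with $x_I\in\mathfrak H_I$, and set
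$$
X_{\mathcal P}=\sup_{x\in T_{\mathcal P}}N(x\otimes g_{\mathcal P^c}),\qquad
s_{\mathcal P}(N)=EX_{\mathcal P},\qquad
w_{\mathcal P}(N)=\sup_{x\in T_{\mathcal P}}EN(x\otimes g_{\mathcal P^c}).
$$
We write $X=X_\varnothing=N(g_{[d]})$. Clearly $w_{\mathcal P}\le s_{\mathcal P}<\infty$, with $w_{\mathcal P}=s_{\mathcal P}$ when $\mathcal P=\varnothing$ or $\mathcal P^c=\varnothing$. Put
$$
S_p(N)=\max_{\mathcal P\ne\varnothing}p^{|\mathcal P|/2}s_{\mathcal P}(N),\qquad
W_p(N)=\max_{\mathcal P\ne\varnothing}p^{|\mathcal P|/2}w_{\mathcal P}(N).
$$
The same notation is used with any finite index set in place of $[d]$.

For a seminorm $\beta$ on a Euclidean space, let
$$
U(\beta)=\{u:\ \langle u,v\rangle\le\beta(v)\text{ for all }v\}.
$$
This set is compact and symmetric, and
$$
\beta(v)=\max_{u\in U(\beta)}\langle u,v\rangle,\qquad \max_{u\in U(\beta)}|u|=\max_{|v|\le1}\beta(v).
$$
For $t\ge1$, let $e_t(\beta)$ be the least $\varepsilon$ such that $U(\beta)$ is covered by at most $e^t$ closed Euclidean balls of radius $\varepsilon$ centered in $U(\beta)$. It depends continuously on $\beta$.

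**Lemma 2.1.** *Let $g$ be a standard Gaussian vector.*

(i) *If $\varphi$ is locally Lipschitz, $\nabla\varphi$ has polynomial growth and $p\ge1$, then*
$$\|\varphi(g)-E\varphi(g)\|_p\le C\sqrt p\,\big\||\nabla\varphi(g)|\big\|_p .$$

(ii) *If $\varphi_1,\dots,\varphi_m$ are $L$-Lipschitz, then $E\max_i(\varphi_i(g)-E\varphi_i(g))\le L\sqrt{2\log m}$.*

(iii) *For vectors $u_1,\dots,u_m$, we have $\sqrt{\log m}\,\min_{i\ne i'}|u_i-u_{i'}|\le C\,E\max_i\langle u_i,g\rangle$.*

(iv) *For every matrix $A$, we have $E|Ag|\ge\sqrt{2/\pi}\,|A|$.*

*Proof.* Part (i) is the Maurey–Pisier inequality [12]. Part (ii) is a standard consequence of Gaussian concentration, and (iii) is Sudakov's minoration; see [9]. For (iv), assume $|A|=1$ and let $\lambda_i$ be the singular values of $A$. By concavity, $(\sum\lambda_i^2g(i)^2)^{1/2}\ge\sum\lambda_i^2|g(i)|$. ∎

The next two lemmas are known, and we include their short proofs. The first gives the upper bound in Theorem 1.2.

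**Lemma 2.2.** *For $p\ge1$ and $\mathcal P\ne\varnothing$,*
$$
p^{|\mathcal P|/2}\|X_{\mathcal P}\|_p\le C_dS_p(N)\qquad\text{and}\qquad\|X-EX\|_p\le C_dS_p(N).
$$

*Proof.* Let $\mathcal P$ be any partial partition and let $l\in\mathcal P^c$. As a function of $g_l$, the variable $X_{\mathcal P}$ is a seminorm with Lipschitz constant $X_{\mathcal P\cup\{\{l\}\}}$. The operators $E_l$ are contractions of $L^p$. Telescoping and Lemma 2.1(i) therefore give
$$
\|X_{\mathcal P}-EX_{\mathcal P}\|_p\le\sum_{l\in\mathcal P^c}\|X_{\mathcal P}-E_lX_{\mathcal P}\|_p\le C\sqrt p\sum_{l\in\mathcal P^c}\|X_{\mathcal P\cup\{\{l\}\}}\|_p .
$$
The first claim follows by induction on $|\mathcal P^c|$. Taking $\mathcal P=\varnothing$ then gives the second. ∎

Now let $g,g_1,g_2,\dots$ be independent standard Gaussian vectors in one Euclidean space $\mathfrak H$. For a symmetric kernel $f\in\mathfrak H^{\odot q}\otimes\mathbb B$, the multiple integral $I_q(f)$ is defined by linearity from
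$$
I_q(h^{\otimes q}\otimes b)=H_q(\langle h,g\rangle)\,b,\qquad |h|=1,
$$
where $H_q$ is the monic Hermite polynomial. Every $\mathbb B$-valued polynomial in $g$ of degree at most $d$ has a unique expansion $F=\sum_{q=0}^dI_q(f_q)$. The following decoupling estimate goes back to [7, 4].

**Lemma 2.3.** *For $p\ge1$, we have $\|F\|_p\asymp_d\sum_{q=0}^d\|\langle f_q,g_{[q]}\rangle\|_p$.*

*Proof.* By Mehler's formula and Jensen's inequality, $\|\sum_q\rho^qI_q(f_q)\|_p\le\|F\|_p$ for $0\le\rho\le1$. Interpolation at $d+1$ values of $\rho$ gives $\|F\|_p\asymp_d\sum_q\|I_q(f_q)\|_p$.

For $q\ge1$, regard $I_q(f)$ as a function on $\mathfrak H$. Let $\varepsilon_i$ be independent random signs and put $\bar g=q^{-1/2}\sum_{i\le q}g_i$. Then
$$
E_\varepsilon\Big[\varepsilon_1\cdots\varepsilon_q\,I_q(f)\Big(q^{-1/2}\sum_{i\le q}\varepsilon_ig_i\Big)\Big]=\frac{q!}{q^{q/2}}\langle f,g_{[q]}\rangle,
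\qquad
E\big[\langle f,g_{[q]}\rangle\,\big|\,\bar g\big]=\frac{I_q(f)(\bar g)}{q^{q/2}} .
$$
It suffices to check these for $f=h^{\otimes q}\otimes b$. The first follows by expanding the leading term of $H_q$, and the second by projecting onto $H_q(\langle h,\bar g\rangle)$. Jensen's inequality now gives $\|I_q(f)\|_p\asymp_q\|\langle f,g_{[q]}\rangle\|_p$. ∎

We also need a Sudakov minoration for chaoses. For order two, estimates of this kind, and the idea of preserving separation while conditioning, are due to Talagrand [13].

**Lemma 2.4.** *Let $\beta$ be a seminorm on $\mathfrak H_{[r]}$ and let $t\ge1$. Then*
$$
e_t(\beta)\le C_r\Big(t^{-1/2}s_\varnothing(\beta)+t^{1/2}\sum_{|\mathcal Q|=2}s_{\mathcal Q}(\beta)\Big),\tag{2.1}
$$
*where the sum is over the partial partitions of $[r]$ with two blocks.*

*Proof.* Let $m=\lceil e^t\rceil$, so that $t\le\log m\le2t$. Take any $u_1,\dots,u_m\in U(\beta)$. For $0\le j<r$, let $u_i^{(j)}\in\mathfrak H_{\{j+1,\dots,r\}}$ be the contraction of $u_i$ with $g_{[j]}$, and set
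$$
\Delta_j=\min_{i\ne i'}\big|u_i^{(j)}-u_{i'}^{(j)}\big| .
$$

Fix $1\le j<r$ and condition on $g_1,\dots,g_{j-1}$. As an operator from $\mathfrak H_j$ to $\mathfrak H_{\{j+1,\dots,r\}}$, each $u_i^{(j-1)}$ has operator norm at most
$$
L_j=\sup\big\{\beta(g_{[j-1]}\otimes y\otimes z):\ y\in\mathfrak H_j,\ z\in\mathfrak H_{\{j+1,\dots,r\}},\ |y|,|z|\le1\big\}.
$$
Hence the functions $g_j\mapsto|u_i^{(j)}-u_{i'}^{(j)}|$, $i\ne i'$, are $2L_j$-Lipschitz. By Lemma 2.1(iv), their means are at least $\sqrt{2/\pi}\,\Delta_{j-1}$. There are at most $m^2$ of them, so Lemma 2.1(ii) applied to their negatives gives
$$
E_j\Delta_j\ge\sqrt{2/\pi}\,\Delta_{j-1}-4L_j\sqrt{\log m}.
$$
For the last factor, Lemma 2.1(iii) gives $\Delta_{r-1}\sqrt{\log m}\le C\,E_r\beta(g_{[r]})$.

Note that $EL_j=s_{\mathcal Q}(\beta)$ for $\mathcal Q=\{\{j\},\{j+1,\dots,r\}\}$. Taking expectations and combining these inequalities, we get $\Delta_0\le\varepsilon$, where $\varepsilon$ is the right-hand side of (2.1).

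Thus a subset of $U(\beta)$ with mutual distances greater than $\varepsilon$ has at most $m-1\le e^t$ points. A maximal such subset provides the centers of the required covering. ∎

**Lemma 2.5 (Sum and difference of independent copies).** *Let $\mathfrak K,\mathfrak H$ be Euclidean spaces, $\nu$ a seminorm on $\mathfrak K\otimes\mathfrak H$, and $g$ a standard Gaussian vector in $\mathfrak H$. For every $t\ge1$,*
$$
\begin{aligned}
E\sup_{|x|\le1}\nu(x\otimes g)\le{}&\sup_{|v|\le1}\nu(v)+2\sup_{|x|\le1}E\nu(x\otimes g)\\
&+2\sqrt{2t}\sup_{|x|,|y|\le1}\nu(x\otimes y)+2E\,e_t\big(\nu(\cdot\otimes g)\big).
\end{aligned}\tag{2.2}
$$

*Proof.* Denote the three suprema on the right by $\alpha$, $w$ and $\sigma$, in this order. View the elements $A$ of $U(\nu)$ as operators from $\mathfrak H$ to $\mathfrak K$. For $h\in\mathfrak H$ put
$$
\rho(h)=\sup_{|x|\le1}\nu(x\otimes h)=\sup_{A\in U(\nu)}|Ah|,\qquad \varepsilon(h)=e_t\big(\nu(\cdot\otimes h)\big).
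$$
We must bound $R=E\rho(g)$.

Let $g'$ be an independent copy of $g$. For $A\in U(\nu)$ we have $E|Ag'|^2=|A|^2\le\alpha^2$. By Jensen's inequality, identity (1.2) and rotation invariance,
$$
R^2-\alpha^2\le E\sup_A\big(|Ag|^2-|A|^2\big)\le E\sup_A\big(|Ag|^2-|Ag'|^2\big)=2E\sup_A\langle Ag,Ag'\rangle .\tag{2.3}
$$

Fix $h\in\mathfrak H$, and let $\mathcal C$ be an $\varepsilon(h)$-net in $U(\nu(\cdot\otimes h))$ with at most $e^t$ points. Every $u\in\mathcal C$ satisfies $|u|\le\rho(h)$. For $A\in U(\nu)$, the vector $Ah$ belongs to $U(\nu(\cdot\otimes h))$. If $u\in\mathcal C$ is a point nearest to it, then
$$
\langle Ah,Ag'\rangle=\langle A,u\otimes g'\rangle+\langle Ah-u,Ag'\rangle\le\nu(u\otimes g')+\varepsilon(h)\rho(g').
$$
Each function $g'\mapsto\nu(u\otimes g')$ has mean at most $\rho(h)w$ and Lipschitz constant at most $\rho(h)\sigma$. By Lemma 2.1(ii),
$$
E\sup_A\langle Ah,Ag'\rangle\le\rho(h)\big(w+\sqrt{2t}\,\sigma\big)+\varepsilon(h)R .
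$$
Integrating in $h$ and using (2.3), we obtain
$$
R^2\le\alpha^2+2R\big(w+\sqrt{2t}\,\sigma+E\varepsilon(g)\big).
$$
Since $R^2\le\alpha^2+bR$ with $b\ge0$ implies $R\le\alpha+b$, this proves (2.2). ∎

## 3. The main results

**Theorem 3.1.** *Let $N$ be a seminorm on $\mathfrak H_{[d]}$ and let $X=N(g_1\otimes\cdots\otimes g_d)$. For all $p\ge1$,*
$$
\|X\|_p\asymp_d EX+W_p(N).\tag{3.1}
$$
*Moreover, for every $\delta>0$ there is a constant $C_{d,\delta}$, depending only on $d$ and $\delta$, such that*
$$
\|X-EX\|_p\le\delta\,EX+C_{d,\delta}\,W_p(N).\tag{3.2}
$$

**Remarks 3.2.**

(1) For $N(v)=\|\langle a,v\rangle\|$, estimate (3.1) is Conjecture 1.3. The term $EX$ corresponds to $\mathcal P=\varnothing$.

(2) In contrast with Theorem 1.2, blocks with several elements are needed. For $X=|\langle g_1,g_2\rangle|$ in $\mathbb R^n$ and $p\le n$, the norm $\|X\|_p$ is of order $\sqrt{pn}$. The mean and the terms with singleton blocks contribute only $\sqrt n+p$, up to constants.

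The upper bounds come from the following comparison.

**Theorem 3.3.** *For every $d\ge1$ and $\delta>0$ there is a constant $C_{d,\delta}$ such that, for all seminorms $N$ of order $d$ and all $p\ge1$,*
$$
S_p(N)\le\delta\,s_\varnothing(N)+C_{d,\delta}\,W_p(N).
$$

*Proof.* We use induction on $d$. For $d=1$ we have $S_p=W_p$. Let $d\ge2$. We use the induction hypothesis in the following form: for every seminorm $M$ of order between $1$ and $d-1$, every partial partition $\mathcal R$ of its index set and every $t\ge1$,
$$
t^{|\mathcal R|/2}s_{\mathcal R}(M)\le C_d\max_{\mathcal Q}t^{|\mathcal Q|/2}w_{\mathcal Q}(M).\tag{3.3}
$$
Here both $\mathcal R$ and $\mathcal Q$ are allowed to be empty.

Fix $N$ and $p$. Write $s_{\mathcal P}=s_{\mathcal P}(N)$ and $W=W_p(N)$, and set
$$
b_k=p^{k/2}\max_{|\mathcal P|=k}s_{\mathcal P}\quad(0\le k\le d),\qquad b_{d+1}=0 .
$$
In Steps 1–3 we show that there is a constant $K$, depending only on $d$, such that
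$$
b_k\le K\big(\lambda^{-1}b_{k-1}+\lambda b_{k+1}+\lambda^dW\big)\qquad\text{for all }1\le k\le d\text{ and }\lambda\ge1 .\tag{3.4}
$$
Fix $k$ and $\lambda$, and put $t=\lambda^2p$.

*Step 1: moving one Gaussian index into a block.* Let $|\mathcal P|=k$ and $\mathcal P^c\ne\varnothing$. Choose a block $I\in\mathcal P$ and an index $l\in\mathcal P^c$. Put
$$
\mathcal R=\mathcal P\setminus\{I\},\qquad J=\mathcal P^c\setminus\{l\},\qquad\mathcal P'=\mathcal R\cup\{I\cup\{l\}\}.
$$
Conditionally on $g_J$, apply Lemma 2.5 to the seminorm
$$
\nu(v)=\sup_{y\in T_{\mathcal R}}N(y\otimes v\otimes g_J),\qquad v\in\mathfrak H_I\otimes\mathfrak H_l,
$$
and then integrate in $g_J$.

The left-hand side of (2.2) becomes $s_{\mathcal P}$. The first and third suprema on the right become $s_{\mathcal P'}$ and $s_{\mathcal P\cup\{\{l\}\}}$. The second becomes
$$
Z=E\sup_{x\in\mathfrak H_I,\ |x|\le1}E_l\,\nu(x\otimes g_l).
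$$

For the last term, apply Lemma 2.4 to the seminorm $\beta=\nu(\cdot\otimes g_l)$ on $\mathfrak H_I$, with $g_l$ and $g_J$ fixed. For every partial partition $\mathcal Q$ of $I$, Fubini's theorem gives $E\,s_{\mathcal Q}(\beta)=s_{\mathcal R\cup\mathcal Q}$. Hence
$$
E\,e_t(\beta)\le C_d\Big(t^{-1/2}s_{\mathcal R}+t^{1/2}\sum_{|\mathcal Q|=2}s_{\mathcal R\cup\mathcal Q}\Big).
$$

The family $\mathcal R$ has $k-1$ blocks. The family $\mathcal P\cup\{\{l\}\}$ and each $\mathcal R\cup\mathcal Q$ in this sum have $k+1$ blocks. Multiplying by $p^{k/2}$, we obtain
$$
p^{k/2}s_{\mathcal P}\le p^{k/2}s_{\mathcal P'}+2p^{k/2}Z+C_d\big(\lambda^{-1}b_{k-1}+\lambda b_{k+1}\big).\tag{3.5}
$$

*Step 2: estimating $Z$.* Define
$$
M(v)=E\sup_{y\in T_{\mathcal R}}N(y\otimes v\otimes g_l),\qquad v\in\mathfrak H_{I\cup J}.
$$
This is a seminorm of order between $1$ and $d-1$, and $Z=s_{\{I\}}(M)$. Applying (3.3) with parameter $t$ gives
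$$
p^{k/2}Z\le C_d\,\lambda^{-1}\max_{\mathcal Q}\ \lambda^{|\mathcal Q|}\,p^{(k-1+|\mathcal Q|)/2}\,w_{\mathcal Q}(M),\tag{3.6}
$$
where $\mathcal Q$ runs over the partial partitions of $I\cup J$.

If $\mathcal Q=\varnothing$, then $w_{\mathcal Q}(M)=s_{\mathcal R}$. The corresponding expression in the maximum is at most $b_{k-1}$.

Suppose $\mathcal Q\ne\varnothing$. For $x\in T_{\mathcal Q}$, let $N_x=N(x\otimes\cdot)$. Its index set is $[d]\setminus\bigcup\mathcal Q$, which contains $l$ and has at most $d-1$ elements. By the definitions,
$$
w_{\mathcal Q}(M)=\sup_{x\in T_{\mathcal Q}}s_{\mathcal R}(N_x),\qquad
w_{\mathcal Q'}(N_x)\le w_{\mathcal Q\cup\mathcal Q'}(N)
$$
for every partial partition $\mathcal Q'$ of that index set. Apply (3.3) to $N_x$, this time with parameter $p$. Since $\mathcal Q\cup\mathcal Q'\neq\varnothing$,
$$
p^{(k-1+|\mathcal Q|)/2}w_{\mathcal Q}(M)\le C_d\max_{\mathcal Q'}p^{(|\mathcal Q|+|\mathcal Q'|)/2}w_{\mathcal Q\cup\mathcal Q'}(N)\le C_dW .
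$$
Substituting both cases into (3.6) yields
$$
p^{k/2}Z\le C_d\big(\lambda^{-1}b_{k-1}+\lambda^dW\big).\tag{3.7}
$$

*Step 3: iteration.* By (3.5) and (3.7),
$$
p^{k/2}s_{\mathcal P}\le p^{k/2}s_{\mathcal P'}+C_d\big(\lambda^{-1}b_{k-1}+\lambda b_{k+1}+\lambda^dW\big).
$$
The family $\mathcal P'$ still has $k$ blocks, and it covers one more index than $\mathcal P$. After at most $d$ repetitions we reach a partition $\mathcal P^*$ of all of $[d]$. For this partition, $p^{k/2}s_{\mathcal P^*}=p^{k/2}w_{\mathcal P^*}(N)\le W$. The same bound covers the case in which $\mathcal P^c$ is empty from the start. This proves (3.4).

*Step 4: absorption.* We claim that for $1\le k\le d+1$ and $0<\delta\le1$,
$$
b_k\le\delta\,b_{k-1}+C_{d,\delta}W.\tag{3.8}
$$
This is trivial for $k=d+1$. Assume that it holds for $k+1$ and all values of $\delta$.

Given $\delta$, take $\lambda=2K/\delta$ in (3.4), where we may assume $K\ge1$. Bound $b_{k+1}$ by (3.8), with $(2K\lambda)^{-1}$ in place of $\delta$. This gives
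$$
b_k\le\tfrac\delta2\,b_{k-1}+\tfrac12\,b_k+C_{d,\delta}W .
$$
As $b_k$ is finite, (3.8) follows for $k$.

Finally, applying (3.8) successively for $k=1,\dots,d$ gives $\max_{k\ge1}b_k\le\delta b_0+C_{d,\delta}W$. This is the assertion of the theorem. ∎

*Proof of Theorem 3.1.* Inequality (3.2) follows from Lemma 2.2 and Theorem 3.3, the latter applied with $\delta/C_d$. It implies the upper bound in (3.1).

The lower bound is known [8, 2], and we recall the argument. Let $\beta$ be a seminorm on $\mathfrak H_I$, and choose $u\in U(\beta)$ with $|u|=\sup_{|x|\le1}\beta(x)$. Conditionally on all factors of $g_I$ but one, $\langle u,g_I\rangle$ is centered Gaussian. By repeated use of Lemma 2.1(iv), its conditional standard deviation has mean at least $(2/\pi)^{(|I|-1)/2}|u|$. Therefore
$$
\|\beta(g_I)\|_p\ge\|\langle u,g_I\rangle\|_p\ge c^{|I|}\sqrt p\,\sup_{|x|\le1}\beta(x).
$$
Apply this to $\beta(v)=\|N(v\otimes g_{[d]\setminus I})\|_p$ for a block $I$ of $\mathcal P$, and then repeat with the other blocks. We get
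$$
\|X\|_p\ge c^d\,p^{|\mathcal P|/2}\sup_{x\in T_{\mathcal P}}\|N(x\otimes g_{\mathcal P^c})\|_p\ge c^d\,p^{|\mathcal P|/2}w_{\mathcal P}(N).
$$
Together with $\|X\|_p\ge EX$, this proves (3.1). ∎

## 4. Applications

### 4.1. The theorem of Latała

Let $N(v)=|\langle a,v\rangle|$ with $a$ real. Suppose that $\mathcal P^c\ne\varnothing$, and let $\mathcal P^*=\mathcal P\cup\{\mathcal P^c\}$. The tensor $g_{\mathcal P^c}$ has identity covariance. Hence, for $x\in T_{\mathcal P}$,
$$
E|\langle a,x\otimes g_{\mathcal P^c}\rangle|\le\|\langle a,x\otimes g_{\mathcal P^c}\rangle\|_2=\sup_{|y|\le1}\langle a,x\otimes y\rangle\le w_{\mathcal P^*}(N).
$$
So every term in (3.1) is dominated by a term indexed by a partition of all of $[d]$. This is Theorem 1.1.

### 4.2. Finite sums of multiple Wiener–Itô integrals

Let $F=P(g)$, where $g$ is standard Gaussian in $\mathfrak H=\mathbb R^n$ and $P:\mathfrak H\to\mathbb B$ is a polynomial of degree at most $d$. For $x\in\mathfrak H^{\otimes r}$ put
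$$
D_xF=\sum x_{i_1,\dots,i_r}\,(\partial_{i_1}\cdots\partial_{i_r}P)(g).
$$
For $1\le k\le d$ define
$$
\sigma_k(F)=\sup\big\{E\|D_{x_1}\cdots D_{x_k}F\|:\ r_j\ge1,\ x_j\in\mathfrak H^{\otimes r_j},\ |x_j|\le1\big\}.
$$
Since $D_xD_y=D_{x\otimes y}$, we have $\sigma_k(F)\le\sigma_1(F)$.

Two-sided estimates for real polynomials were obtained by Adamczak and Wolff [3], and were extended to $L_q$-valued polynomials in [2]. We follow their reduction to homogeneous chaoses.

**Theorem 4.1.** *For every Banach space $\mathbb B$, every $p\ge1$ and every $\delta>0$,*
$$
\|F\|_p\asymp_d E\|F\|+\max_{1\le k\le d}p^{k/2}\sigma_k(F),\tag{4.1}
$$
$$
\big\|\,\|F\|-E\|F\|\,\big\|_p\le\delta\,E\|F\|+C_{d,\delta}\max_{1\le k\le d}p^{k/2}\sigma_k(F).\tag{4.2}
$$

*Proof.* Write $F=\sum_qI_q(f_q)$ and $N_q(v)=\|\langle f_q,v\rangle\|$. For $x\in\mathfrak H^{\otimes r}$,
$$
D_xF=\sum_{q\ge r}\frac{q!}{(q-r)!}\,I_{q-r}(f_q\otimes_rx),
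$$
where $\otimes_r$ is the contraction of $r$ indices. Lemma 2.3 with $p=1$ gives
$$
E\|D_xF\|\asymp_d\sum_{q\ge r}EN_q(x\otimes g_{\{r+1,\dots,q\}}).
$$
As the kernels are symmetric, it follows that
$$
\sigma_k(F)\asymp_d\max_{k\le q\le d}\ \max_{|\mathcal P|=k}w_{\mathcal P}(N_q).\tag{4.3}
$$
Now (4.1) follows from Lemma 2.3, (3.1) and (4.3).

For (4.2), note that $\varphi=\|P\|$ satisfies $|\nabla\varphi(g)|\le\sup_{h\in\mathfrak H,\,|h|\le1}\|D_hF\|$ almost surely. Apply Lemma 2.1(i), and then apply Lemma 2.3 to the derivative of $P$, a polynomial with values in the space of operators from $\mathfrak H$ to $\mathbb B$. Together with Lemma 2.2, this gives
$$
\big\|\,\|F\|-E\|F\|\,\big\|_p\le C_d\sum_{q=1}^d\sqrt p\,\Big\|\sup_{|h|\le1}N_q(h\otimes g_{\{2,\dots,q\}})\Big\|_p\le C_d\sum_{q=1}^dS_p(N_q).
$$
We conclude by Theorem 3.3, (4.3) and the bound $\sum_qs_\varnothing(N_q)\le C_dE\|F\|$ from Lemma 2.3. ∎

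**Remark 4.2.** By (4.1) with $p=1$, the seminorms $\sigma_k(F)$ are bounded by $C_dE\|F\|$. Since no constant depends on $n$, they extend by continuity, together with Theorem 4.1, to $L^1$-limits of polynomials of degree at most $d$ in an isonormal Gaussian process.

### 4.3. Tail estimates

For nonconstant $F$ and $t>0$, put
$$
\eta_F(t)=\min_{1\le k\le d}\Big(\frac t{\sigma_k(F)}\Big)^{2/k},
$$
where terms with $\sigma_k(F)=0$ are omitted.

**Corollary 4.3.** *For all $t,\delta>0$,*
$$
\mathbb P\Big(\big|\,\|F\|-E\|F\|\,\big|>\delta E\|F\|+t\Big)\le e\cdot\exp\big(-\eta_F(t)/C_{d,\delta}\big),
$$
$$
\mathbb P\big(\|F\|\ge C_d^{-1}E\|F\|+t\big)\ge C_d^{-1}\exp\big(-C_d\,\eta_F(t)\big).
$$

*Proof.* For the first bound take $p=\eta_F(t)/L$, with $L\ge1$. If $p<1$, the bound is trivial. Otherwise $\max_kp^{k/2}\sigma_k(F)\le t/\sqrt L$. Apply (4.2) with $\delta/e$, and Markov's inequality in the form $\mathbb P(|Z|>e\|Z\|_p)\le e^{-p}$. The bound follows when $L$ is large in terms of $d$ and $\delta$.

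By (4.1), we have $\|F\|_{2p}\le C_d\|F\|_p$. The Paley–Zygmund inequality then gives
$$
\mathbb P\big(\|F\|\ge\tfrac12\|F\|_p\big)\ge\tfrac14\,C_d^{-2p}.
$$
Again by (4.1), there is $\kappa\in(0,1]$, depending only on $d$, with
$$
\tfrac12\|F\|_p\ge\kappa\big(E\|F\|+\max_kp^{k/2}\sigma_k(F)\big).
$$
For $p=\max(1,\eta_F(t)/\kappa^2)$ the right-hand side is at least $\kappa E\|F\|+t$. This proves the second bound. ∎

**Example 4.4.** Let $F=\sum_{i,j}a_{ij}(g(i)g(j)-\mathbf 1_{i=j})$, where $(a_{ij})$ is symmetric with entries in $\mathbb B$. Then (4.1) reads
$$
\begin{aligned}
\|F\|_p\asymp{}&E\|F\|+\sqrt p\sup_{|x|\le1}E\Big\|\sum a_{ij}x_i\,g(j)\Big\|\\
&+\sqrt p\sup_{\sum x_{ij}^2\le1}\Big\|\sum a_{ij}x_{ij}\Big\|+p\sup_{|x|,|y|\le1}\Big\|\sum a_{ij}x_iy_j\Big\|,
\end{aligned}
$$
with universal constants. This is the Banach space form of the Hanson–Wright inequality conjectured in [1].

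## 5. Further applications

### 5.1. Concentration of norms

For a centered Gaussian vector, the norm concentrates around its mean exactly when the largest standard deviation of a unit functional is negligible compared with that mean. The small parameter in (4.2) allows us to extend this criterion to polynomials.

**Theorem 5.1.** *Let $F_n$ be Gaussian polynomials of degree at most $d$, with values in arbitrary Banach spaces, such that $E\|F_n\|=1$. As $n\to\infty$, the following conditions are equivalent:*

(α) $\|F_n\|\to1$ *in probability;*

(β) $E\|F_n\|^2\to1$*;*

(γ) $\sigma_1(F_n)\to0$.

*Proof.* Assume (γ). Since $\sigma_k\le\sigma_1$, inequality (4.2) with $p=2$ gives $\limsup_n\operatorname{Var}\|F_n\|\le\delta^2$ for every $\delta>0$. This is (β), which implies (α) by Chebyshev's inequality.

Assume (α). By (4.1) and Remark 4.2, the sequence $\|F_n\|$ is bounded in every $L^p$. Hence $\|F_n\|_p\to1$ for each $p$. The lower bound in (4.1) now gives $\sqrt p\,\limsup_n\sigma_1(F_n)\le C_d$. Letting $p\to\infty$ proves (γ). ∎

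### 5.2. Discrete homogeneous chaos

Let $\mathbf Z=(Z_1,\dots,Z_n)$ have independent centered coordinates with $\mathbb P(|Z_i|>t)\le2e^{-t^2/2}$. Let
$$
Q(z)=\sum_{i_1<\dots<i_d}a_{i_1,\dots,i_d}\,z_{i_1}\cdots z_{i_d}
$$
be a nonzero form with coefficients in $\mathbb B$. As in [1], upper bounds pass from $Q(g)$ to $Q(\mathbf Z)$ by convexity.

**Proposition 5.2.** *For every $t>0$,*
$$
\mathbb P\big(\|Q(\mathbf Z)\|>C_d\,E\|Q(g)\|+t\big)\le e\cdot\exp\big(-\eta_{Q(g)}(t)/C_d\big).
$$

*Proof.* Let $\xi$ be standard normal and independent of $\mathbf Z$, and let $\varepsilon$ be its sign. For $s\ge0$,
$$
\mathbb P(|\xi|>s)\ge\sqrt{2/\pi}\,e^{-(1+s)^2/2}\ge2e^{-2(1+s)^2}.
$$
So $|Z_i|$ is stochastically dominated by $2+2|\xi|$. Moreover, $\varepsilon=\sqrt{\pi/2}\,E[\xi\mid\varepsilon]$. Symmetrization and Jensen's inequality give, for every convex $\varphi\ge0$,
$$
E\varphi(Z_i)\le E\varphi(2\varepsilon|Z_i|)\le E\varphi(4\varepsilon+4\xi)\le\tfrac12E\varphi(8\varepsilon)+\tfrac12E\varphi(8\xi)\le E\varphi(11\xi).
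$$
The function $\|Q\|^p$ is convex in each coordinate. Replacing the coordinates one at a time, we get $\|Q(\mathbf Z)\|_p\le11^d\|Q(g)\|_p$. Now apply (4.1) and Markov's inequality, as in Corollary 4.3. ∎
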